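\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbf{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\begin{document}
\title{Global well-posedness and scattering for the defocusing, cubic wave equation in three dimensions for nonradial data in $\dot H^{1/2}\times\dot H^{-1/2}$ with arbitrarily little angular regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract:} We consider the three dimensional defocusing, cubic wave equation with large data and no symmetry. We prove global well-posedness and scattering for all data in the critical space $\dot H^{1/2}\times\dot H^{-1/2}$ whose orbit under rotations is H\"older continuous with some positive exponent. This contains Dodson's theorem for radial data. It also implies global well-posedness for arbitrary data in $H^s\times H^{s-1}$ for every $s>\frac12$, where the previous range was $s>\frac{13}{18}$. The proof combines a weighted $L^2$ estimate, the energy flux through cones, and long time Strichartz estimates on cylinders.

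\section{Introduction}

The subject of this paper is the initial value problem
\begin{equation}\label{wave}
u_{tt}-\Delta u+u^3=0,\qquad (u,u_t)(0)=f=(u_0,u_1),\qquad u:\R\times\R^3\to\R .
\end{equation}
The rescaling
\begin{equation}\label{scaling}
u(t,x)\mapsto\lambda u(\lambda t,\lambda x)
\end{equation}
takes solutions to solutions, and acts isometrically on data in the critical space $\cH=\dot H^{1/2}(\R^3)\times\dot H^{-1/2}(\R^3)$. Lindblad and Sogge \cite{LS} solved (\ref{wave}) locally in time for data in $\cH$. At lower regularity the problem is ill-posed \cite{LS,CCT}.

Smooth solutions are global \cite{J}, thanks to conservation of the energy
\begin{equation}
E(u(t))=\int \tfrac12u_t^2+\tfrac12|\nabla u|^2+\tfrac14u^4\,dx .
\end{equation}
The energy lies half a derivative above $\cH$, and no conservation law is known to bound the $\cH$ norm. It is nevertheless conjectured that every $f\in\cH$ gives a global solution which scatters. For radial data, Dodson \cite{D} proved global well-posedness in $\cH\cap(\dot H^s\times\dot H^{s-1})$ for all $s>\frac12$. He later added scattering for weighted data \cite{Dw}, and then reached the endpoint.

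\begin{theorem}\label{tradial}
If $f\in\cH$ is radial, the solution to (\ref{wave}) is global and scatters, and $\|u\|_{L^4(\R^{1+3})}$ is bounded by a function of $\|f\|_{\cH}$.
\end{theorem}

\emph{Proof:} See \cite{Dcrit}.

We use the following terminology. Let $\Box=\partial_t^2-\Delta$, let $S(t)f$ be the free wave with data $f$, and let $\Box^{-1}F$ be the Duhamel integral of $F$.

\begin{definition}[Well-posedness]
Let $X$ be a space of data. A solution on an interval $I\ni0$ is a function with $(u,u_t)\in C(I;X)$, lying in $L^4(J\times\R^3)$ for each compact $J\subset I$, such that $u=S(t)f-\Box^{-1}(u^3)$. Global well-posedness means that there is a unique solution on $\R$, and that it depends continuously on $f$ in these topologies.
\end{definition}

\begin{definition}[Scattering]
A global solution scatters in $X$ if there are $f^\pm\in X$ such that $(u,u_t)(t)-(S(t)f^\pm,\partial_tS(t)f^\pm)\to0$ in $X$ as $t\to\pm\infty$.
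\end{definition}

Much less is known without symmetry. Kenig, Ponce and Vega \cite{KPV} obtained global well-posedness for $s>\frac34$; see also \cite{GP,BC}. Roy \cite{Roy} treated $H^s\times H^{s-1}$ for $s>\frac{13}{18}$, which to our knowledge is the best previous range. Nonradial results in critical Besov spaces built on $L^1$ appear in \cite{DB}. Recently Su and Zhao \cite{SZ} reached $s>\frac12$ for the nonradial cubic Schr\"odinger equation. They expected the same range to be attainable for (\ref{wave}), but left this open.

We work at the critical regularity itself. For $0<\sigma\le1$ put
\begin{equation}
[f]_\sigma=\sup_{O\in SO(3),\ O\ne I}\frac{\|f\circ O-f\|_{\cH}}{|O-I|^\sigma}.
\end{equation}
This quantity is invariant under (\ref{scaling}). It vanishes for radial data, and it is finite when $(1-\Delta_{S^2})^{\sigma/2}f\in\cH$.

\begin{theorem}[Main theorem]\label{main}
Suppose $f\in\cH$ and $[f]_\sigma<\infty$ for some $0<\sigma\le1$. Then the solution to (\ref{wave}) is global and scatters in $\cH$. Moreover, if $\|f\|_{\cH}+[f]_\sigma\le A$, then
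\begin{equation}\label{uniform}
\|u\|_{L^4(\R^{1+3})}\le C(\sigma,A)<\infty .
\end{equation}
\end{theorem}

Theorem \ref{tradial} is the case $[f]_\sigma=0$. On a bounded set, extra derivatives supply angular regularity for free. So the radial hypothesis can be removed altogether from the main theorem of \cite{D}.

\begin{corollary}\label{cor}
Let $s>\frac12$. Then (\ref{wave}) is globally well-posed for arbitrary data in $\cH\cap(\dot H^s\times\dot H^{s-1})$, and for arbitrary data in $H^s\times H^{s-1}$. In the first space the solution also scatters, provided that for some $\gamma>0$
\begin{equation}\label{decay}
\|(1-\psi(x/R))f\|_{\cH}=O(R^{-\gamma})\qquad\text{as }R\to\infty .
\end{equation}
Here $\psi$ is the smooth cutoff of definition \ref{dLP}.
\end{corollary}

The proof descends from the Fourier truncation method \cite{B,KPV}. As in \cite{Dcrit}, we write $u=V+w$, where $V$ is rough and small, and $w$ has finite energy and obeys Morawetz estimates. As in \cite{D}, the high frequencies of $w$ are controlled by a long time Strichartz estimate, proved by induction on frequency. Two obstacles remain.

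First, \cite{D} bounds the product of a high frequency wave and a finite energy function by means of the radial Sobolev embedding. Our substitute starts from the Strichartz estimate in the form $\|aS(t)f\|_{L^2}\lesssim\|a\|_{L^4}\|f\|_{\cH}$. We show that at frequency $N$, up to a logarithm, the $L^4$ norm of $a$ need only be taken over $\frac1N$ neighborhoods of cones. For a defocusing solution of energy $E$, the flux bounds that norm by $(E/N)^{1/4}$.

\textbf{Remark:} This estimate comes from an interpolation of Stein--Tomas type. Its closest relatives are the estimates with Morrey weights in \cite{RV,KS} and the Mizohata--Takeuchi type inequalities in \cite{CIW}. Using the flux to control the Duhamel term goes back to \cite{J}. The paper \cite{SZ} also feeds a bilinear $L^2$ estimate into an induction on frequency, but obtains it from an interaction identity.

Second, the induction in \cite{D} starts from a bound which grows with the length of the time interval. At $s=\frac12$ there is no power of $N$ to pay for this. We therefore run the induction on cylinders of radius $R$, where the Morawetz estimate gives a starting bound independent of time. This controls all frequencies above a small power of $R$. Angular regularity is known to improve the decay of waves \cite{St}. Here it makes $V$ decay like a small power of $R$, which is enough to sum over $R$. Scattering then follows by conformal compactification \cite{C}, and (\ref{uniform}) by a profile decomposition \cite{BG}, used as in \cite{Dcrit}.

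We do not know how to obtain the decay of $V$ with no angular hypothesis. Thus the conjecture for arbitrary $f\in\cH$ is not proved here. The constant in (\ref{uniform}) is not explicit.

\section{Linear estimates for the wave equation}

This section collects the linear estimates used later. Frequencies and convolutions refer to the $x$ variable. We write $\partial=\nabla_{t,x}$ and $\la x\ra=1+|x|$. For $A\subset\R^3$, $L^p(A)$ means $L^p_{t,x}(\R\times A)$. On functions defined for all times, $\Box^{-1}$ is the retarded solution operator.

\begin{definition}[Partitions of unity]\label{dLP}
Fix a smooth, radially nonincreasing $\psi$ on $\R^3$, equal to $1$ on $|x|\le1$ and to $0$ on $|x|\ge2$. The letters $L,M,N,R$ denote powers of two. Let $P_{\le N}$ have symbol $\psi(\xi/N)$, and put $P_N=P_{\le N}-P_{\le N/2}$ and $P_{>N}=1-P_{\le N}$.

Let $\chi_1=\psi$, and $\chi_R(x)=\psi(x/R)-\psi(2x/R)$ for $R\ge2$. These sum to $1$ and are supported in $A_1=\{|x|\le2\}$ and $A_R=\{R/2\le|x|\le2R\}$.
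\end{definition}

We also fix a Schwartz function $\eta\ge0$ with $\int\eta=1$, positive on $|x|\le1$, with Fourier support in $|\xi|\le1$.

\begin{theorem}[Strichartz estimates \cite{Str,GV}]\label{tS}
If $\Box v=H$ with data $f$, then
\[
\|v\|_{L^4}+\|(v,v_t)\|_{L^\infty_t\cH}\lesssim\|f\|_{\cH}+\|H\|_{L^{4/3}} .
\]
Also $N^{-1/6}\|S(t)P_Nf\|_{L^3_tL^6_x}+N^{1/6}\|S(t)P_Nf\|_{L^6_tL^3_x}\lesssim\|P_Nf\|_{\cH}$.
\end{theorem}

The first estimate, applied on intervals where the $L^4$ norm is small, gives the usual local theory; see \cite{LS} and \cite[Section 2]{Dcrit}.

\begin{theorem}[Local theory]\label{tlocal}
\begin{enumerate}
\item Each $f\in\cH$ has a unique maximal solution. Its $L^4$ norm is infinite near any finite endpoint of its lifespan. A solution in $L^4(\R^{1+3})$ scatters. For small data $\|u\|_{L^4}\lesssim\|f\|_{\cH}$. Each $f^\pm\in\cH$ is the scattering state of a solution defined near $t=\pm\infty$.
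\item If two solutions have $L^4(I\times\R^3)$ norm at most $K$, then their difference in $L^4\cap C(I;\cH)$ is at most $C(K)$ times the difference of their data, or of their scattering states.
\item Suppose $\|v\|_{L^4(I\times\R^3)}\le K$, and $\|\Box v+v^3\|_{L^{4/3}(I\times\R^3)}+\|(v,v_t)(0)-f\|_{\cH}$ is small enough depending on $K$. Then the solution with data $f$ exists on $I$ and has $L^4$ norm at most $K+1$.
\end{enumerate}
\end{theorem}

\begin{definition}[Cone norms]
A cone is a function $\tau(x)=t_0+\mu|x-x_0|$ with $|\mu|\le1$. Taking suprema over all cones, set
\[
\|a\|_{\cC}^4=\sup_\tau\int|a(\tau(x),x)|^4dx,\qquad
\|a\|_{\cC_N}^4=\sup_\tau\iint\frac{|a(t,x)|^4}{\la N(t-\tau(x))\ra^{10}}\,dx\,dt,
\]
\[
\|v\|_{Z(A)}=\sup_{\|a\|_{\cC}\le1}\|av\|_{L^2(A)},\qquad
\|v\|_{X_N(A)}=\sup_{\|a\|_{\cC_N}\le1}\|av\|_{L^2(A)} .
\]
The norms $L^p_r$ and $Z_r$ are the suprema of the $L^p(B)$ and $Z(B)$ norms over all balls $B\subset\R^3$ of radius $r$.
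\end{definition}

The norms $\cC$, $\cC_N$, $L^p_r$ and $Z_r$ are translation invariant, so convolution with an $L^1$ kernel is bounded on them. Time slices are cones, so $\|a\|_{L^\infty_tL^4_x}\le\|a\|_{\cC}$. By Fubini's theorem and duality,
\begin{equation}\label{emb}
\begin{gathered}
\|a\|_{\cC_N}\le\|a\|_{L^4},\qquad \|a\|_{\cC_N}\lesssim N^{-1/4}\|a\|_{\cC},\\
\|v\|_{L^4(A)}+N^{1/4}\|v\|_{Z(A)}\lesssim\|v\|_{X_N(A)} .
\end{gathered}
\end{equation}

Fix $m\in C_0^\infty(\R^3\setminus\{0\})$. Let $T_N$ denote either $\Box^{-1}m(D/N)$ or $N^{-1}\partial_t\Box^{-1}m(D/N)$.

\begin{lemma}\label{lkernel}
The operator $T_N$ is a spacetime convolution with a kernel obeying
\begin{equation}\label{kernel}
|K_N(t,x)|\lesssim N^2\la Nx\ra^{-1}\la N(t-|x|)\ra^{-10}.
\end{equation}
For any balls $B,B'\subset\R^3$ of radii $r,r'$,
\begin{equation}\label{LE}
\|1_BT_N1_{B'}\|_{L^2\to L^2}\lesssim N^{-1}(rr')^{1/2}.
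\end{equation}
\end{lemma}

\emph{Proof:} By scaling take $N=1$. The kernel of $\Box^{-1}m(D)$ is $1_{t>0}\frac t{4\pi}\int_{S^2}k(x-t\omega)d\omega$, with $k$ a Schwartz function. Since
\[
\int_{S^2}\la x-t\omega\ra^{-14}d\omega\lesssim\la t\ra^{-2}\la t-|x|\ra^{-11},
\]
both this kernel and its time derivative satisfy (\ref{kernel}).

For (\ref{LE}) we argue as in \cite[Section 2]{D}, starting from the classical local energy estimate $\|\partial S(t)f\|_{L^2_r}\lesssim r^{1/2}\|f\|_{\dot H^1\times L^2}$. Let $H$ be supported in $\R\times B'$, and let $H_j$ be its restriction to $jr'\le t<(j+1)r'$. By Minkowski's and H\"older's inequalities, $\|\partial\Box^{-1}H_j\|_{L^2_r}\lesssim(rr')^{1/2}\|H_j\|_{L^2}$. By the sharp Huygens principle the supports of the $\Box^{-1}H_j$ have bounded overlap. Hence $\|\partial\Box^{-1}H\|_{L^2_r}\lesssim(rr')^{1/2}\|H\|_{L^2}$. Finally, $T_1H$ is obtained from $\partial\Box^{-1}H$ by convolution with an $L^1$ kernel. $\blacksquare$

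\begin{theorem}[Weighted estimates]\label{tweight}
Let $N,R,R'\ge1$, and let $B$ be a ball of radius $R$.
\begin{enumerate}
\item[(a)] If $a$ or $b$ is supported in $\R\times B$, then
\[
\|aT_N(bg)\|_{L^2}\lesssim\ln(2NR)\,\|a\|_{\cC_N}\|b\|_{\cC_N}\|g\|_{L^2}.
\]
\item[(b)] If in addition the other weight is supported at distance at least $R'\ge R$ from $\R\times B$, the logarithm may be replaced by $(R/R')^{1/4}$.
\item[(c)] If $f$ has Fourier support in $N/4\le|\xi|\le4N$, then
\[
\|S(t)f\|_{X_N(B)}+N^{-1}\|\partial_tS(t)f\|_{X_N(B)}\lesssim\ln(2NR)\|f\|_{\cH}.
\]
\item[(d)] If $H$ is supported in $\R\times A_R$, then
\[
\|\Box^{-1}P_{>N}H\|_{L^4(A_{R'})}\lesssim\min(1,R/R')^{1/5}\|H\|_{L^{4/3}}.
\]
\end{enumerate}
\end{theorem}

\emph{Proof:} We may take $a,b$ nonnegative and bounded. Let $Q,Q'\subset\R^3$ be sets at distance $d$, contained in balls of radii $r,r'$. Let $U=1_QT_N1_{Q'}$, with kernel $U(z,z')$. By the Cauchy--Schwarz inequality,
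\[
|U(b^2g)(z)|^2\le\Big(\int|U(z,z')|b^4(z')dz'\Big)\Big(\int|U(z,z')||g(z')|^2dz'\Big).
\]
By (\ref{kernel}) the first factor is $\lesssim N^2(1+Nd)^{-1}\|b\|_{\cC_N}^4$. Multiply by $a^4(z)$, integrate in $z$, and use (\ref{kernel}) again. This gives
\[
\|a^2Ub^2\|_{L^2\to L^2}\lesssim N^2(1+Nd)^{-1}\|a\|_{\cC_N}^2\|b\|_{\cC_N}^2 .
\]
Apply the three lines theorem to $a^\zeta Ub^\zeta$ on $0\le\operatorname{Re}\zeta\le2$, with (\ref{LE}) on the line $\operatorname{Re}\zeta=0$. The result is
\begin{equation}\label{block}
\|aUb\|_{L^2\to L^2}\lesssim\Big(\frac{N(rr')^{1/2}}{1+Nd}\Big)^{1/2}\|a\|_{\cC_N}\|b\|_{\cC_N}.
\end{equation}

For (b), let one of the sets be $B$, and the other the shell at distance $\sim\rho$ from $B$. The factor in (\ref{block}) is $O((R/\rho)^{1/4})$. Sum over dyadic $\rho\ge R'$.

For (a), by (b) we may assume that both weights are supported in $\R\times3B$. Cover $3B\times3B$ by disjoint Whitney pairs $Q\times Q'$. These are dyadic cubes of a common side $\rho$, with $N^{-1}\le\rho\lesssim R$, at distance $d\lesssim\rho$, and with $d\ge\rho$ unless $\rho=N^{-1}$. The factor in (\ref{block}) is $O(1)$ for each pair. For fixed $\rho$, each cube occurs in boundedly many pairs, so their sum obeys the same bound. There are $O(\ln(2NR))$ values of $\rho$.

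For (c), use the $TT^*$ argument. Let $\tilde P_N$ be a smooth projection equal to $1$ on the support of $\hat f$. We must bound, between two copies of $a$, the operator with kernel $\cos((t-t')|\nabla|)|\nabla|^{-1}\tilde P_N^2$. Its part $t>t'$ has the form $T_N$, and its part $t<t'$ is the adjoint. So (a) applies. The function $N^{-1}\partial_tS(t)f$ is another free wave with data of the same size.

For (d), write $H=bg$ with $b=|H|^{1/3}$. Theorem \ref{tS}, part (b) and (\ref{emb}) give
\[
\|1_{A_{R'}}\Box^{-1}P_M1_{A_R}\|_{L^{4/3}\to L^4}\lesssim\min(1,R/R')^{1/4}
\]
for all $M,R,R'\ge1$. Summing over the annuli, for every $H$,
\[
\|\la x\ra^{1/5}\Box^{-1}P_MH\|_{L^4}\lesssim\|\la x\ra^{1/5}\tilde P_MH\|_{L^{4/3}} .
\]
For $p=4$ and $p=\frac43$, $\la x\ra^{p/5}$ is a Muckenhoupt weight for $L^p$, so the weighted Littlewood--Paley theorem holds \cite{Ku}. Since $\frac43\le2\le4$, we may square and sum over $M>N$ to get
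\[
\|\la x\ra^{1/5}\Box^{-1}P_{>N}H\|_{L^4}\lesssim\|\la x\ra^{1/5}H\|_{L^{4/3}}.
\]
This proves (d) for $R'\ge R$. The other case is theorem \ref{tS}. $\blacksquare$

The next lemma measures both the solution and the source on cylinders of a fixed radius. Functions on $[0,T]$ are always extended by zero when their norms are taken.

\begin{lemma}\label{lcyl}
Let $N,R\ge1$. Suppose $v$ has Fourier support in $N/2\le|\xi|\le2N$, and $\Box v=\sum_ik_i*(b_ig_i)$ on $[0,T]$, with $\|k_i\|_{L^1_x}\lesssim1$. Then for every ball $B$ of radius $R$, uniformly in $T$,
\begin{multline*}
\|v\|_{X_N(B)}+N^{-1}\|v_t\|_{X_N(B)}\\
\lesssim\ln(2NR)\Big(\frac{\|\partial v(0)\|_{L^2_x}+R^{-1/2}\|\partial v\|_{L^2_R}}{N^{1/2}}+\sum_i\|b_i\|_{\cC_N}\|g_i\|_{L^2_R}\Big).
\end{multline*}
\end{lemma}

\emph{Proof:} Let $x_0$ be the center of $B$ and $\chi(x)=\eta(\frac{x-x_0}{4R})$. Then $\chi\gtrsim1$ on $B$, and $\Box(\chi v)=\chi\Box v+H$ with $H=-2\nabla\chi\cdot\nabla v-(\Delta\chi)v$. The functions $\chi v$, $\chi\Box v$ and $H$ have Fourier support in $N/4\le|\xi|\le4N$. Since $\|v\|_{L^2_R}\lesssim N^{-1}\|\nabla v\|_{L^2_R}$,
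\[
\|\partial(\chi v)\|_{L^2}+R\|H\|_{L^2}\lesssim\|\partial v\|_{L^2_R}.
\]
Let $I_j=[jR,(j+1)R]\cap[0,T]$. Put $t_0=0$. For $j\ge1$ choose $t_j\in I_{j-1}$ minimizing $\|\partial(\chi v)(t)\|_{L^2_x}$. Let $J_j=[t_j,\max I_j]$. These intervals have bounded overlap, so
\[
\sum_j\Big(\|\partial(\chi v)(t_j)\|_{L^2_x}^2+\|1_{J_j}H\|_{L^1_tL^2_x}^2\Big)\lesssim\|\partial v(0)\|_{L^2_x}^2+R^{-1}\|\partial v\|_{L^2_R}^2 .
\]
On $I_j$, apply Duhamel's formula to $\chi v$ from time $t_j$. Theorem \ref{tweight}(c) and Minkowski's inequality handle the data and $H$. With a superscript $y$ denoting translation, the remaining term is
\[
\sum_i\int k_i(y)\,T_N(b_i^y\,1_{J_j}\chi g_i^y)\,dy .
\]
It is handled by theorem \ref{tweight}(a), because $\sum_j\|1_{J_j}\chi g_i^y\|_{L^2}^2\lesssim\|g_i\|_{L^2_R}^2$. Squaring and summing in $j$ proves the lemma. $\blacksquare$

Finally we turn to angular regularity. For $0<\kappa\le1$ let $\zeta_\kappa$ be a smooth, conjugation invariant probability density on $SO(3)$, supported in $|O-I|\le\kappa$, with $|\zeta_\kappa|+\kappa|\nabla\zeta_\kappa|\lesssim\kappa^{-3}$. Put $\Pi_\kappa f=\int\zeta_\kappa(O)\,f\circ O\,dO$. This is a contraction on $\cH$ which commutes with rotations and with $P_N$, and
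\begin{equation}\label{smooth}
\|f-\Pi_\kappa f\|_{\cH}\le\kappa^\sigma[f]_\sigma .
\end{equation}
Let $\nu$ be the finite measure on $[-1,1]$ consisting of $(1-\mu^2)^{-1/2}d\mu$ and unit masses at $\pm1$. For $g\ge0$ on $\R$ define
\[
\Phi_g(t,x)=\la x\ra^{-1}\int g(t+\mu|x|)\,d\nu(\mu).
\]
For fixed $\mu$ the level sets of $t+\mu|x|$ are cones. Integrating over them first gives
\begin{equation}\label{Phi}
\begin{gathered}
\|\Phi_g\|_{L^4(A_R)}\lesssim R^{-1/4}\|g\|_{L^4},\qquad \|\Phi_g\|_{Z(A_R)}\lesssim R^{-1/4}\|g\|_{L^2},\\
\|a^2\Phi_g\|_{L^2(A_R)}\lesssim R^{-1}\|a\|_{\cC}^2\|g\|_{L^2}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lfar}
If $f$ has Fourier support in $N/2\le|\xi|\le2N$, there is $g$ such that
\[
|S(t)\Pi_\kappa f(x)|\le N\Phi_g(Nt,Nx),\qquad\|g\|_{L^2\cap L^\infty}\lesssim\kappa^{-4}\|f\|_{\cH}.
\]
\end{lemma}

\emph{Proof:} By scaling take $N=1$. Polar coordinates in $\xi$ give
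\[
S(t)f(x)=\int_{S^2}(\partial_sh)(t+x\cdot\omega,\omega)\,d\omega ,
\]
where $\|h\|_{L^2(\R\times S^2)}\lesssim\|f\|_{\cH}$ and $h(s,\omega)$ has frequency $\sim1$ in $s$. Thus $g_0(s)=\|h(s)\|_{L^2(S^2)}+\|\partial_sh(s)\|_{L^2(S^2)}$ has $L^2\cap L^\infty$ norm $O(\|f\|_{\cH})$.

Replacing $f$ by $\Pi_\kappa f$ replaces $h$ by $h_\kappa(s,\omega)=\int\zeta_\kappa(O)h(s,O\omega)dO$. The $C^1(S^2)$ norms of $h_\kappa(s)$ and $\partial_sh_\kappa(s)$ are $O(\kappa^{-4}g_0(s))$. Let $r=|x|$, and let $\bar h(s,\mu)$ be the mean of $h_\kappa(s,\cdot)$ over the circle $\omega\cdot x=\mu r$. Then $|\partial_\mu\bar h|\lesssim\kappa^{-4}(1-\mu^2)^{-1/2}g_0(s)$, and
\begin{align*}
\frac1{2\pi}S(t)\Pi_\kappa f(x)&=\int_{-1}^1(\partial_s\bar h)(t+\mu r,\mu)\,d\mu\\
&=\frac1r\Big(\bar h(t+r,1)-\bar h(t-r,-1)-\int_{-1}^1(\partial_\mu\bar h)(t+\mu r,\mu)\,d\mu\Big).
\end{align*}
Use the first line for $r\le1$ and the second for $r>1$. $\blacksquare$

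\section{Proof of an a priori bound}

Throughout this section $0<\sigma\le1$ is fixed, and
\[
c=\frac\sigma{40},\qquad\delta=\frac c{10}.
\]
Implicit constants may depend on $\sigma$, but never on the time $T$. For Schwartz data, the solution to (\ref{wave}) is global and remains in the Schwartz class.

\begin{theorem}\label{tapriori}
There is $\epsilon=\epsilon(\sigma)>0$ with the following property. Let $f=f'+f''$, where $f',f''$ are Schwartz, $f''$ has Fourier support in $|\xi|\ge2$, and
\begin{equation}\label{small}
E(f')+\|f''\|_{\cH}+[f'']_\sigma\le\epsilon .
\end{equation}
Then $\|u\|_{L^4([0,T]\times\R^3)}\le1+T^{1/4}$ for all $T>0$.
\end{theorem}

We begin by splitting the solution. For $N\ge2$ put $\kappa_N=N^{-1/\sigma}$ and $f_N=\Pi_{\kappa_N}P_Nf''$. For $R\ge1$ let $N_R$ be the largest power of two not exceeding $R^\delta$. Define $V$ and $w=u-V$ by
\begin{equation}\label{V}
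\begin{gathered}
V=\sum_{N\ge2}S(t)f_N-\sum_{R\ge1}\Box^{-1}P_{>N_R}(\chi_RG),\\
G=u^3-w^3=3wuV+V^3 .
\end{gathered}
\end{equation}
Then
\begin{equation}\label{w}
\Box w+w^3=-F,\qquad F=\sum_{R\ge1}P_{\le N_R}(\chi_RG).
\end{equation}
By (\ref{smooth}), $\|P_Nf''-f_N\|_{H^1\times L^2}\lesssim\epsilon N^{-1/2}$. Hence $E(w(0))\lesssim\epsilon$.

With $u$ given, (\ref{V}) is a cubic wave equation for $V$ with Schwartz data and coefficients. The operator $\sum_RP_{>N_R}\chi_R$ is the adjoint of a pseudodifferential operator with symbol in $S^0_{1,0}$, so it is bounded on all polynomially weighted $H^k$ spaces. By the usual energy estimates, $V$ exists and remains Schwartz for as long as $\|\partial V(t)\|_{L^2_x}$ is bounded. This is the same as $\|\partial w(t)\|_{L^2_x}$ being bounded.

\begin{definition}
For the restrictions of $V$ and $w$ to $[0,T]$, let
\[
\|V\|_W=\sup_{R\ge1}R^c\big(\|V\|_{L^4(A_R)}+\|V\|_{Z(A_R)}\big),
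\]
\begin{multline*}
\cE=\|\partial w\|_{L^\infty_tL^2_x}^2+\|w\|_{\cC}^4+\sup_\tau\int(w_t+\nabla\tau\cdot\nabla w)^2(\tau(x),x)\,dx\\
+\sup_{r\ge1}\big(r^{-1}\|\partial w\|_{L^2_r}^2+r^{-3}\|w\|_{L^2_r}^2\big).
\end{multline*}
\end{definition}

Both quantities are finite and continuous in $T$, because $V$ and $w$ are smooth curves in the Schwartz class. For the suprema over cones, compare $\tau$ on $[0,T']$ with $\frac T{T'}\tau$ on $[0,T]$, where $T<T'$.

Theorem \ref{tapriori} is proved by a bootstrap. Until the end of the section assume that
\begin{equation}\label{boot}
\cE+\|V\|_W\le1,
\end{equation}
and write $\alpha=\epsilon+\|V\|_W$. Summing over annuli gives $\|V\|_{L^4}+\|V\|_{Z(\R^3)}\lesssim\|V\|_W$. With $g_R=3\chi_RuV$ and $h_R=\chi_RV^2$,
\begin{equation}\label{source}
\chi_RG=wg_R+Vh_R,\qquad\|g_R\|_{L^2}+\|h_R\|_{L^2}\lesssim R^{-c}\|V\|_W .
\end{equation}

In what follows $y$ denotes any one of $w$, $w_t$, $\partial_jw$. We claim that
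\begin{equation}\label{ycone}
\|P_{\le N}y\|_{\cC}\lesssim N\qquad\text{for }N\ge1 .
\end{equation}
Only $y=w_t$ needs an argument. Fix a cone $\tau$ and consider
\[
x\mapsto\big(P_{\le N}w_t+\nabla\tau\cdot\nabla P_{\le N}w\big)(\tau(x),x).
\]
This is an average, against the kernel of $P_{\le N}$, of the functions $w_t+\nabla\tau'\cdot\nabla w$ on spatial translates $\tau'$ of $\tau$. So its $L^2_x$ norm is $O(1)$. By Bernstein's inequality it is bounded by $O(N^{3/2})$. Hence its $L^4_x$ norm is $O(N^{3/4})$. Since $\|\nabla P_{\le N}w\|_{\cC}\lesssim N$, (\ref{ycone}) follows.

\begin{theorem}[Long time Strichartz estimate]\label{tlong}
If $R\ge1$ and $N\ge R^{\delta^2}$, then
\[
\|P_Ny\|_{L^4_R}\lesssim N^{2/3},\qquad\|P_Ny\|_{Z_R}\lesssim N^{5/12},\qquad\|P_Nw\|_{Z_R}\lesssim N^{-7/12}.
\]
\end{theorem}

\emph{Proof:} Fix $R$. With $B$ ranging over balls of radius $R$, let
\begin{gather*}
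s_N=\sup_B\big(\|P_Nw\|_{X_N(B)}+N^{-1}\|P_Nw_t\|_{X_N(B)}\big),\\
\mathcal S(N)=\sum_{M\ge N}\|P_Mw\|_{Z_R}.
\end{gather*}
By (\ref{emb}) it suffices to show that $s_N\lesssim N^{-1/3}$.

For any $N\ge1$, apply lemma \ref{lcyl} to $P_Nw$. We have $P_N((P_{\le N/16}w)^3)=0$. Therefore $P_N(w^3)=P_N(bg)$, where
\[
b=|w|+|P_{\le N/16}w|,\qquad|g|\le b\,|P_{>N/16}w| .
\]
Since $\|b\|_{\cC}\lesssim1$, we have $\|b\|_{\cC_N}\lesssim N^{-1/4}$ and $\|g\|_{L^2_R}\lesssim\mathcal S(N/8)$. Only the terms with $N_{R'}\ge N/2$ contribute to $P_NF$. By (\ref{source}) they add $\lesssim\sum(R')^{-c}\lesssim N^{-10}$ to the sum in lemma \ref{lcyl}. Hence
\begin{equation}\label{rec1}
s_N\lesssim\ln(2NR)\big(N^{-1/2}+N^{-1/4}\mathcal S(N/8)\big).
\end{equation}
Let $\beta=\delta^2/2$. For $N\ge R^\beta$ the logarithm is $O(\ln(2N))$. Since $\|P_Mw\|_{Z_R}\lesssim M^{-1/4}s_M$, summing (\ref{rec1}) gives
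\begin{equation}\label{rec2}
\mathcal S(N)\lesssim N^{-2/3}+N^{-1/3}\mathcal S(N/8)\qquad\text{for }N\ge R^\beta .
\end{equation}

For the base case write $P_Mw=k*\nabla w$, and cut $k$ into its restrictions to cubes of side $R$. For $M\ge\frac18$ their $L^{4/3}$ norms sum to $O(M^{-1/4})$. By H\"older's and Young's inequalities,
\[
\|P_Mw\|_{Z_R}\le\sup_B\|1_BP_Mw\|_{L^2_tL^4_x}\lesssim M^{-1/4}\|\nabla w\|_{L^2_R}\lesssim M^{-1/4}R^{1/2}.
\]
Thus $\mathcal S(\frac18)\lesssim R^{1/2}$.

Fix an integer $n\ge2+\frac3{4\beta}$, and let $N\ge R^{2\beta}/8$. If $N\ge8^nR^\beta$, then $n$ applications of (\ref{rec2}) give
\[
\mathcal S(N)\lesssim N^{-2/3}+N^{-n/3}R^{1/2}\lesssim N^{-2/3}.
\]
Otherwise $R$ and $N$ are bounded, and the same estimate follows from the base case. Inserting it into (\ref{rec1}) finishes the proof. $\blacksquare$

Next we estimate the rough part. The second assertion below holds because each frequency of $V$ is forced only near the time axis.

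\begin{lemma}\label{lV}
We have
\begin{equation}\label{Vbound}
\|V\|_W\lesssim\epsilon+(\cE^{1/4}+\|V\|_W)\|V\|_W .
\end{equation}
For every $M\ge1$ there is $g$ such that
\begin{equation}\label{Vfar}
|P_{\le M}V|\le\Phi_g,\qquad\|g\|_{L^2\cap L^\infty}\lesssim M^{5/\delta}\alpha .
\end{equation}
\end{lemma}

\emph{Proof:} Consider first the free part of (\ref{V}). Its $L^4$ norm is $O(\epsilon)$ by theorem \ref{tS}. Its $Z(A_1)$ norm is $\lesssim\sum_NN^{-1/4}\ln(2N)\epsilon$ by theorem \ref{tweight}(c). For $R\ge2$, split $f_N=\Pi_\kappa f_N+(1-\Pi_\kappa)f_N$ with $\kappa=(NR)^{-1/20}$. Use lemma \ref{lfar} and (\ref{Phi}) on the first piece, and (\ref{smooth}) and theorem \ref{tweight}(c) on the second:
\begin{align*}
\|S(t)f_N\|_{L^4(A_R)}+\|S(t)f_N\|_{Z(A_R)}&\lesssim\big(\kappa^{-4}(NR)^{-1/4}+\kappa^\sigma\ln(2NR)\big)\epsilon\\
&\lesssim(NR)^{-c}\epsilon .
\end{align*}
Summing in $N$, the free part has $W$ norm $O(\epsilon)$.

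Now let $N>N_R$, so that $\ln(2NR)\lesssim\ln(2N)$. If $g$ is supported in $\R\times A_R$, parts (a) and (b) of theorem \ref{tweight} give
\[
\|\Box^{-1}P_N(bg)\|_{X_N(A_{R'})}\lesssim\ln(2N)\min(1,R/R')^{1/4}\|b\|_{\cC_N}\|g\|_{L^2}.
\]
For $wg_R$ we have $\|w\|_{\cC_N}\lesssim N^{-1/4}\cE^{1/4}$, so the $L^4$ and $Z$ norms can both be summed in $N$. For $Vh_R$, the factor $N^{1/4}$ in the last estimate of (\ref{emb}) lets us sum the $Z$ norms, and theorem \ref{tweight}(d) bounds the $L^4$ norm. By (\ref{source}), the $L^4(A_{R'})$ and $Z(A_{R'})$ norms of $\Box^{-1}P_{>N_R}(\chi_RG)$ are therefore
\[
\lesssim\min(1,R/R')^{1/5}R^{-c}(\cE^{1/4}+\|V\|_W)\|V\|_W .
\]
Since $0<c<\frac15$, summing in $R$ proves (\ref{Vbound}).

In (\ref{Vfar}) only frequencies $N\le2M$ occur. By lemma \ref{lfar}, the free part contributes $\lesssim\sum_{N\le2M}N\kappa_N^{-4}\epsilon\lesssim M^{1+4/\sigma}\epsilon$ to the norm of $g$. In the Duhamel part $N_R<N\le2M$, which forces $R\lesssim M^{1/\delta}$. By (\ref{kernel}),
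\[
|P_{\le M}P_N\Box^{-1}(\chi_RG)(t,x)|\lesssim\frac{N^2R^3}{\la x\ra}\int_0^T\frac{\|\chi_RG(t')\|_{L^1_x}}{\la t-|x|-t'\ra^2}\,dt' .
\]
By (\ref{source}) and H\"older's inequality, $\|\chi_RG(t')\|_{L^1_x}$ has norm $O(R\alpha)$ in $L^2_{t'}+L^{4/3}_{t'}$. By Young's inequality the right side is then at most $\Phi_g$, for some $g$ with $\|g\|_{L^2\cap L^\infty}\lesssim N^2R^4\alpha$. The sum over $N$ and $R$ is $O(M^{2+4/\delta}\alpha)$. $\blacksquare$

It remains to bound $\cE$. Call a pair $(\phi,y)$ admissible in the following three cases.
\begin{enumerate}
\item[(i)] $y=w_t$, and $\phi=1_{t\le\tau(x)}$ for a cone $\tau$.
\item[(ii)] $y=\partial_jw$, and $\phi=\phi(x)$ has Fourier support in $|\xi|\le1$, with $|\phi|\le1$.
\item[(iii)] $y=w$, and $\phi=\phi(x)$ has Fourier support in $|\xi|\le1$, with $|\phi|\le\la x-x_0\ra^{-1}$ for some $x_0$.
\end{enumerate}
Let $\mathcal I$ be the supremum of $|\int_0^T\!\int\phi yF\,dx\,dt|$ over admissible pairs.

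\begin{lemma}\label{lmult}
$\cE\lesssim\epsilon+\mathcal I$.
\end{lemma}

\emph{Proof:} The energy density $e$ of $w$ satisfies $\partial_te-\nabla\cdot(w_t\nabla w)=-w_tF$. Given a cone $\tau$, let $\bar\tau=\min(\max(\tau,0),T)$, and integrate over $0\le t\le\bar\tau(x)$:
\[
\int(e+w_t\nabla\bar\tau\cdot\nabla w)(\bar\tau(x),x)\,dx\le E(w(0))+\mathcal I .
\]
Since $|\nabla\bar\tau|\le1$, the integrand is at least $\frac12(w_t+\nabla\bar\tau\cdot\nabla w)^2+\frac14w^4$. It equals $e$ when $\tau$ is constant. This bounds the first three terms of $\cE$.

For the last term we average the multiplier of Morawetz \cite{M} over its center. Let $B$ be the ball of center $x_0$ and radius $r\ge1$. Put $\eta_B=r^{-3}\eta(\frac{x-x_0}r)$ and $\rho=|x|*\eta_B$. Then $\rho$ is convex, $\nabla^2\rho\gtrsim r^{-1}$ on $B$, and
\[
|\nabla\rho|\le1,\qquad\Delta\rho\lesssim(r+|x-x_0|)^{-1},\qquad-\Delta^2\rho=8\pi\eta_B .
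\]
With $\mathcal Mw=\nabla\rho\cdot\nabla w+\frac12(\Delta\rho)w$,
\[
-\frac d{dt}\int w_t\,\mathcal Mw\,dx=\int\nabla^2\rho(\nabla w,\nabla w)+2\pi\eta_Bw^2+\tfrac14(\Delta\rho)w^4+F\mathcal Mw\,dx .
\]
Hardy's inequality and the energy bound control the boundary terms, and the last term is covered by (ii) and (iii). Thus
\[
r^{-1}\int_0^T\!\!\int_B|\nabla w|^2+w^4+r^{-2}w^2\,dx\,dt\lesssim\epsilon+\mathcal I
\]
for all such balls. Finally, with $q=r^2\eta_B$,
\[
\int qw_t^2\,dx=\frac d{dt}\int qww_t\,dx+\int q(|\nabla w|^2+w^4)-\tfrac12(\Delta q)w^2+qwF\,dx .
\]
Integrating in time, and using the rapid decay of $q$, gives the same bound for $r^{-1}\int_0^T\!\int_Bw_t^2$. $\blacksquare$

\begin{lemma}[Energy increment]\label{lgrowth}
$\mathcal I\lesssim\alpha$.
\end{lemma}

\emph{Proof:} Fix an admissible pair and $R\ge1$, and let $N=N_R$. Since $N\le R^{c/10}$, it is enough to prove
\begin{equation}\label{goal}
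\Big|\iint P_{\le N}(\phi y)\,\chi_RG\,dx\,dt\Big|\lesssim NR^{-c}\alpha .
\end{equation}
Let $L$ be the largest power of two not exceeding $R^{\delta^2}$, so $1\le L\le N$. Let $\phi_0=P_{\le1}\phi$ in case (i), and $\phi_0=\phi$ otherwise. Then $P_{\le N}(\phi y)=\Psi_1+\Psi_2+\Psi_3$, where
\begin{gather*}
\Psi_1=P_{\le N}(\phi_0P_{>L}y),\qquad\Psi_2=P_{\le N}((\phi-\phi_0)y),\\
\Psi_3=P_{\le N}(\phi_0P_{\le L}y).
\end{gather*}
By (\ref{source}), the terms $\Psi_1$ and $\Psi_2$ are acceptable once we show that
\begin{equation}\label{goal2}
\|\Psi_i\|_{L^4_R}+\|\Psi_i\|_{Z_R}\lesssim N,\qquad i=1,2 .
\end{equation}

In $\Psi_1$ only the pieces $P_{N'}y$ with $L<N'\le16N$ survive. So (\ref{goal2}) follows from theorem \ref{tlong}.

The term $\Psi_2$ occurs only in case (i). At a fixed time, either $\phi$ is constant and $P_{>N'}\phi=0$, or $\phi$ jumps across the sphere $\Gamma_t=\{x:\tau(x)=t\}$. In the second case
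\begin{equation}\label{layer}
|P_{>N'}\phi|\lesssim\la N'\operatorname{dist}(x,\Gamma_t)\ra^{-10}\le\la N'(t-\tau(x))\ra^{-10}.
\end{equation}
Take $N'=1$ here. By H\"older's inequality and (\ref{ycone}), the $L^4$ and $Z(\R^3)$ norms of $(P_{>1}\phi)P_{\le16N}w_t$ are $\lesssim\|P_{\le16N}w_t\|_{\cC_1}\lesssim N$.

For $N'>16N$, the Fourier supports give
\[
\Psi_{2,N'}:=P_{\le N}\big((P_{>1}\phi)P_{N'}w_t\big)=P_{\le N}\big((P_{>N'/8}\phi)P_{N'}w_t\big).
\]
Let $k$ be the absolute value of the kernel of $P_{\le N}$. The $\frac1{N'}$ neighborhood of a sphere fills a fraction $O(N/N')$ of any ball of radius $\frac1N$. So (\ref{layer}) gives $k*|P_{>N'/8}\phi|\lesssim N/N'$. By H\"older's inequality,
\[
|\Psi_{2,N'}|\lesssim(N/N')^{1-1/p}\big(k*|P_{N'}w_t|^p\big)^{1/p}.
\]
Use $p=4$ for the $L^4_R$ norm and $p=2$ for the $Z_R$ norm. By translation invariance and theorem \ref{tlong},
\[
\|\Psi_{2,N'}\|_{L^4_R}+\|\Psi_{2,N'}\|_{Z_R}\lesssim\Big(\frac N{N'}\Big)^{3/4}(N')^{2/3}+\Big(\frac N{N'}\Big)^{1/2}(N')^{5/12}.
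\]
Summing over $N'>16N$ proves (\ref{goal2}).

The term $\Psi_3$ has Fourier support in $|\xi|\le4L$. By (\ref{ycone}) and (\ref{boot}),
\begin{equation}\label{Psi3}
\|\Psi_3\|_{\cC}\lesssim L,\qquad\|\Psi_3\|_{L^2_r}\lesssim r^{1/2}\quad\text{for }r\ge1 .
\end{equation}
In case (iii), the second bound is obtained by splitting dyadically in $\la x-x_0\ra$. Let $M=16L$, $w_l=P_{\le L}w$ and $w_h=P_{>L}w$. Then $M^{5/\delta}\lesssim R^{c/2}$, so (\ref{Vfar}) and (\ref{Phi}) give
\begin{equation}\label{Vlow}
\begin{gathered}
\|w^2P_{\le M}V\|_{L^2(A_R)}\lesssim R^{-1+c/2}\alpha,\\
\|P_{>M}V\|_{Z(A_R)}\le\|V\|_{Z(A_R)}+\|P_{\le M}V\|_{Z(A_R)}\lesssim R^{-c}\alpha .
\end{gathered}
\end{equation}
Now write
\[
G=V(3wV+V^2)+3w^2P_{\le M}V+3(w+w_l)w_hP_{>M}V+3w_l^2P_{>M}V,
\]
and pair each term with $\chi_R\Psi_3$. By (\ref{Psi3}), (\ref{Vlow}) and theorem \ref{tlong}, the first three pairings are bounded by constant multiples of
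\begin{gather*}
\|\Psi_3\|_{\cC}\|V\|_{Z(A_R)}\|3wV+V^2\|_{L^2}\lesssim LR^{-c}\alpha,\\
\|\Psi_3\|_{L^2(A_R)}\|w^2P_{\le M}V\|_{L^2(A_R)}\lesssim R^{-1/2+c/2}\alpha,\\
\|\Psi_3\|_{\cC}\|P_{>M}V\|_{Z(A_R)}\|w+w_l\|_{\cC}\|w_h\|_{Z(A_R)}\lesssim LR^{-c}\alpha .
\end{gather*}
In the fourth, $(P_{\le L}\chi_R)\Psi_3w_l^2$ has Fourier support in $|\xi|\le10L$, so it is orthogonal to $P_{>M}V$. Hence $\chi_R$ may be replaced by $P_{>L}\chi_R$, which is $O(R^{-1}\la x\ra^{-4})$. The fourth pairing is then
\[
\lesssim R^{-1}\|\la x\ra^{-4}\Psi_3\|_{L^2}\|w_l\|_{L^\infty}\|w_l\|_{\cC}\|V\|_{Z(\R^3)}\lesssim R^{-1}L^{3/4}\alpha .
\]
All four bounds are $O(NR^{-c}\alpha)$, which proves (\ref{goal}). $\blacksquare$

\emph{Proof of theorem \ref{tapriori}:} For small $T$ we have $\cE+\|V\|_W\lesssim\epsilon$. Suppose that $\cE+\|V\|_W\le\epsilon^{1/2}$ on $[0,T]$. If $\epsilon$ is small, (\ref{Vbound}) gives $\|V\|_W\lesssim\epsilon$. Then lemmas \ref{lmult} and \ref{lgrowth} give $\cE\lesssim\epsilon$. By continuity these improved bounds hold for as long as $V$ exists, and therefore for all $T$. In particular $\|V\|_{L^4}\le1$ and $\|w\|_{L^\infty_tL^4_x}\le1$. $\blacksquare$

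\section{Proof of the main theorem}

\emph{Proof of theorem \ref{main}, global existence:} Let $f'=P_{\le2}f$ and $f''=P_{>2}f$. Rescale $f$ by (\ref{scaling}) and let $\lambda\to0$. By dominated convergence, $\|f'\|_{\dot H^1\times L^2}$ and $\|f''\|_{\cH}$ tend to zero, while $\|f\|_{\cH}$ and $[f]_\sigma$ do not change. Moreover
\[
E(f')\lesssim(1+\|f\|_{\cH}^2)\|f'\|_{\dot H^1\times L^2}^2,\qquad[f'']_{\sigma/2}^2\le2\|f''\|_{\cH}[f]_\sigma .
\]
The data $f^n=\psi(x/n)P_{\le n}f$ are smooth and compactly supported. They converge to $f$ in $\cH$, and $[f^n]_\sigma\lesssim[f]_\sigma$, because the cutoffs commute with rotations and are uniformly bounded on $\cH$. So for a fixed small $\lambda$ and all large $n$, the $f^n$ satisfy (\ref{small}) with $\sigma/2$ in place of $\sigma$.

By theorem \ref{tapriori} and time reversal, their solutions are bounded in $L^4([-T,T]\times\R^3)$ for each $T$. By theorem \ref{tlocal} they converge to a global solution with data $f$.

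\emph{Scattering:} We use the following standard facts about the Penrose transform; see \cite{C,N,GN}. Let $\theta$ be the distance from the north pole of $S^3$. The relations $\tilde t\pm\theta=2\arctan(t\pm|x|)$ map $\R^{1+3}$ onto the region $\mathcal D=\{|\tilde t|+\theta<\pi\}$ of $\R\times S^3$. If $u=(\cos\tilde t+\cos\theta)\tilde u$, then $\|u\|_{L^4(\R^{1+3})}=\|\tilde u\|_{L^4(\mathcal D)}$, and (\ref{wave}) becomes
\begin{equation}\label{cyl}
(\partial_{\tilde t}^2-\Delta_{S^3}+1)\tilde u+\tilde u^3=0 .
\end{equation}
The linear equations correspond in the same way. The induced map $f\mapsto\tilde f$ on data is an isomorphism of $\cH$ onto $\tilde{\cH}=H^{1/2}(S^3)\times H^{-1/2}(S^3)$. It commutes with $SO(3)$, acting by the rotations that fix the poles.

The set $\mathcal K=\{|\tilde t|\le1,\ \theta\le\pi/2\}$ is compact in $\mathcal D$. Together with its image under the reflection $\theta\mapsto\pi-\theta$, it covers $[-1,1]\times S^3$. So the homogeneous $L^4$ Strichartz estimate holds on $[-1,1]\times S^3$. The inhomogeneous one follows by duality and the Christ--Kiselev lemma \cite{CK}. Hence part 2 of theorem \ref{tlocal} holds for (\ref{cyl}) on bounded intervals.

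Let $\tilde f^n$ be any smooth data converging to $\tilde f$ in $\tilde{\cH}$. By conservation of energy they have global smooth solutions $\tilde u^n$. These give solutions $u^n$ of (\ref{wave}) whose data converge to $f$. Since $u$ is global, part 3 of theorem \ref{tlocal} bounds the $u^n$ in $L^4$ on every bounded time interval. So the $\tilde u^n$ are bounded in $L^4(\mathcal K)$. The reflection preserves (\ref{cyl}) and commutes with $SO(3)$, so the same argument applies to the reflected data. Thus the $\tilde u^n$ are bounded in $L^4([-1,1]\times S^3)$, and they converge in $C([-1,1];\tilde{\cH})$ to a solution $\tilde u$.

Apply the Lipschitz estimate to $\tilde u$ and $\tilde u\circ O$. It shows that the data of $\tilde u$ at times $\pm1$ again have finite $[\,\cdot\,]_\sigma$. So the argument can be restarted from those times. After four steps, the $\tilde u^n$ are bounded in $L^4([-\pi,\pi]\times S^3)$. Hence the $u^n$ are bounded in $L^4(\R^{1+3})$. By Fatou's lemma $u\in L^4(\R^{1+3})$, and so $u$ scatters.

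\emph{The bound (\ref{uniform}):} Suppose that $\|f_n\|_{\cH}+[f_n]_\sigma\le A$ and $\|u_n\|_{L^4}\to\infty$. Let $\mathcal G$ be the group of maps $v\mapsto\lambda v(\lambda t+t_0,\lambda x)$. Through free waves it acts unitarily on $\cH$, and it commutes with rotations.

We first prove an inverse Strichartz estimate. Suppose that a sequence $r_n\in\cH$ satisfies
\begin{equation}\label{class}
\limsup_n\|r_n\|_{\cH}\le A,\qquad\limsup_n\|r_n\circ O-r_n\|_{\cH}\le A|O-I|^\sigma\ \text{ for all }O,
\end{equation}
and that $\|S(t)r_n\|_{L^4}\ge b>0$. We claim that, along a subsequence, there are $g_n\in\mathcal G$ such that $g_n^{-1}r_n$ has a weak limit of norm at least $b'=b'(b,A,\sigma)>0$.

Let $v_N=S(t)P_Nr_n$. By the Littlewood--Paley inequality and theorem \ref{tS},
\[
b^4\lesssim\sum_{M\le N}\|v_M\|_{L^4}\|v_N\|_{L^4}\|v_M\|_{L^3_tL^6_x}\|v_N\|_{L^6_tL^3_x}\lesssim A^2\sup_N\|v_N\|_{L^4}^2 .
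\]
After rescaling, $\|v_1\|_{L^4}\gtrsim b^2/A$. By (\ref{class}), $\limsup_n\|(1-\Pi_\kappa)r_n\|_{\cH}\le A\kappa^\sigma$. So $\Pi_\kappa v_1$ obeys the same lower bound for a small $\kappa=\kappa(b,A,\sigma)$ and large $n$. By lemma \ref{lfar}, $\Pi_\kappa v_1$ is bounded in $L^{7/2}$ and is $O(\la x\ra^{-1})$. Hence $|\Pi_\kappa v_1|$ is bounded below at some point $(t_n,x_n)$ with $x_n$ bounded. Translating time by $t_n$ proves the claim.

If $g_n^{-1}r_n\rightharpoonup\varphi$, then $[\varphi]_\sigma\le A$. Also $r_n-g_n\varphi$ again satisfies (\ref{class}), since subtracting a weak limit asymptotically decreases both norms. So the claim can be iterated as in \cite{BG}. Along a subsequence,
\[
f_n=\sum_{j\le J}g_n^j\varphi^j+r_n^J,\qquad\lim_{J}\limsup_n\|S(t)r_n^J\|_{L^4}=0 .
\]
Here $\sum_j\|\varphi^j\|_{\cH}^2\le A^2$, $[\varphi^j]_\sigma\le A$, and $(g_n^j)^{-1}g_n^k$ leaves every compact subset of $\mathcal G$ when $j\ne k$.

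We may assume that the time shift of $g_n^j$ converges to some $t^j\in[-\infty,\infty]$. Let $U^j$ be the solution asymptotic to $S(t)\varphi^j$ as $t\to t^j$. By part 2 of theorem \ref{tlocal}, its data at times near $t^j$ have finite $[\,\cdot\,]_\sigma$. So $U^j\in L^4(\R^{1+3})$ by what we have already proved. By the small data theory, $\sum_j\|U^j\|_{L^4}^4<\infty$.

Put $v_n^J=\sum_{j\le J}g_n^jU^j+S(t)r_n^J$. Approximation by compactly supported functions shows that $\|g_n^jU^j\cdot g_n^kU^k\|_{L^2}\to0$ for $j\ne k$. Hence $\limsup_n\|v_n^J\|_{L^4}$ is bounded uniformly in $J$, and
\[
\lim_J\limsup_n\|\Box v_n^J+(v_n^J)^3\|_{L^{4/3}}=0 .
\]
The data of $v_n^J$ differ from $f_n$ by $o(1)$ in $\cH$. Part 3 of theorem \ref{tlocal} now bounds $\|u_n\|_{L^4}$, a contradiction. $\blacksquare$

\emph{Proof of corollary \ref{cor}:} First let $f\in\cH\cap(\dot H^s\times\dot H^{s-1})$ satisfy (\ref{decay}). Write
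\[
f=\psi(x/R)P_{\le R}f+\psi(x/R)P_{>R}f+(1-\psi(x/R))f .
\]
Multiplication by $x_i\psi(x/R)$ has norm $O(R)$ on $\cH$. So the angular derivatives $x_i\partial_j-x_j\partial_i$ of the first term are $O(R^2)$ in $\cH$. Therefore
\[
\|f\circ O-f\|_{\cH}\lesssim_f R^2|O-I|+R^{1/2-s}+R^{-\gamma}.
\]
Taking $R\sim|O-I|^{-1/3}$ shows that $[f]_\sigma<\infty$ for some $\sigma>0$. By theorem \ref{main}, $u\in L^4(\R^{1+3})$. In particular this covers compactly supported data in either space of the corollary.

Now let $f$ be arbitrary data in either space. Then $S(t)f$ lies in $L^4$ on bounded time intervals. So there is a maximal solution, which continues as long as its $L^4$ norm is finite. Suppose that its forward lifespan $T$ is finite. For $\rho>0$ consider the following subsets of $[0,T)\times\R^3$:
\[
\Omega_1=\{|x|\ge\rho+t\},\qquad\Omega_2=\{|x|\le\rho+2T-t\}.
\]
They cover $[0,T)\times\R^3$, and each contains the backward light cones of its points. So the inhomogeneous Strichartz estimate holds with both norms restricted to either set.

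For large $\rho$, the $L^4$ norm of $S(t)f$ on $\Omega_1$ is small. A continuity argument then gives $u\in L^4$ on $\Omega_1$. On $\Omega_2$, uniqueness shows that $u$ agrees with the solution whose data are $\psi(\frac x{\rho+2T})f$, and that solution lies in $L^4(\R^{1+3})$. Thus $u\in L^4([0,T)\times\R^3)$, a contradiction. Negative times are treated in the same way.

Finally, apply theorem \ref{tS} to $|\nabla|^{s-1/2}\Box^{-1}(u^3)$, and to differences of solutions, on intervals where $\|u\|_{L^4}$ is small. The fractional product rule gives
\[
\||\nabla|^{s-1/2}(u^3)\|_{L^{4/3}}\lesssim\|u\|_{L^4}^2\||\nabla|^{s-1/2}u\|_{L^4}.
\]
It follows that the solution remains in the space of its data and depends continuously on them. When $f\in\cH\cap(\dot H^s\times\dot H^{s-1})$ and $u\in L^4(\R^{1+3})$, finitely many such intervals cover $\R$, and $u$ scatters in that space. $\blacksquare$

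\end{document}
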